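# Tracy–Widom universality for last passage percolation in $n\times n^a$ rectangles for all $a<3/4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For i.i.d. weights with all moments finite, the last passage time across an $n\times n^a$ rectangle is known to have Tracy–Widom fluctuations when $a<3/7$. Bodineau and Martin predicted in 2005 that cancellation in the Brownian approximation should extend this to $a<3/4$. We prove this prediction, and improve the known range under every moment assumption of order $p>2$.

## 1. Introduction

Let $\omega_{l,i}$ be i.i.d. with mean $0$ and variance $1$. Let $Y(n,k)$ be the largest total weight of an up-right lattice path from $(0,1)$ to $(n,k)$. Its fluctuations are conjectured to follow the GUE Tracy–Widom law $F_2$ for all sufficiently integrable weights.

**Previous results.** Let $k=\lfloor n^a\rfloor$ and $E|\omega|^p<\infty$. Bodineau and Martin [BM] proved the Tracy–Widom limit for
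$$a<\frac{3(p-2)}{7p},$$
hence for $a<3/7$ when all moments exist. Baik and Suidan [BS] independently obtained $a<3/14$ for $p=4$. McKeown and Zhang [MZ] recently proved convergence to the directed landscape in the range of [BM]. To my knowledge, that range has not been enlarged for general weights.

In [BM, §3.1], Bodineau and Martin predicted that the error of the Brownian approximation has fluctuations of order $\sqrt k$, although its size is of order $k$. They noted that this would give $a<3/4$.

**Theorem 1.** *Suppose $E|\omega|^p<\infty$ with $p>2$, and let $k=\lfloor n^a\rfloor$ with*
$$0<a<\frac{3(p-2)}{4p+6}.$$
*There are deterministic $c_n$ such that*
$$\frac{Y(n,k)-c_n}{n^{1/2}k^{-1/6}}\Rightarrow F_2 .$$
*In particular, this holds for every $a<3/4$ if all moments are finite.*

*More precisely, let $\lambda_k$ be the top eigenvalue of a $k\times k$ GUE matrix with entries of variance one. For every $\eta>0$ there are couplings and constants $c_n'$ such that, with probability tending to one,*
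$$|Y(n,k)-c_n'-\sqrt n\,\lambda_k|\le n^\eta (nk)^{1/p}\sqrt k .$$

The range is strictly larger than that of [BM] for every $p>2$. The directed landscape limit also holds in it (Section 6). The centering is not explicit, and we make no claim for $a\ge 3/4$.

**Conventions.** A quantity is *negligible* if it is $O(k^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We write $X\lesssim Y$, or $X=\tilde O(Y)$, if $|X|\le(\log k)^CY$. Here $C$ may depend on fixed exponents and on the constants hidden in the hypotheses. Levels and positions are polynomially bounded in $k$, and we freely intersect polynomially many w.o.p. events. Put $F[x,y]=F(y)-F(x)$.

Let $B_i$ be independent two-sided Brownian motions, called *lines*, and set
$$L_{i,j}(x,y)=\max_{x=t_i\le\dots\le t_j=y}\ \sum_{r=i+1}^jB_r[t_{r-1},t_r],\qquad \psi_\ell(u)=(\sqrt u-\sqrt\ell)^2 .$$
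A *cell* consists of the increments of one line on an interval $[j,j+1]$, $j\in\mathbb Z$, together with an independent uniform variable. Let $W_i(x,y)$, $x\le y$, be a measurable function of $x,y$ and the cells of line $i$ that meet $[x,y]$. Assume that this rule is invariant under integer shifts in both directions, and that $W_i$ takes finitely many values on bounded sets. Define $T_{i,j}$ like $L_{i,j}$, with $W_r(t_{r-1},t_r)$ in place of $B_r[t_{r-1},t_r]$.

**Theorem 2.** *Fix $c,\eta>0$. Suppose that w.o.p. $|W_i(x,y)-B_i[x,y]|\le\varepsilon(1+y-x)$ for all $i,x,y$, where $\varepsilon\le k^{-1/6-c}$. Then there are deterministic $\alpha,\beta=o(1)$ such that w.o.p., for all $i,x$, $1\le\ell\le k$ and $0\le u\le k^2$,*
$$\big|(T-L)_{i,i+\ell}(x,x+u)-\alpha\ell-\beta(u-\ell)\big|\le\varepsilon k^{1/6+\eta}\big(\ell^{1/3}+\psi_\ell(u)\big).$$

**Method.** Our Brownian approximation resembles that of Houdré and Litherland [HL]; see also [GW]. They write the longest increasing subsequence of a random word, pathwise, as an endpoint term plus a maximum of difference walks at ordered turning points. They then replace the walks by Brownian motions. Here the analogous identity reads
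$$L_{0,k}(0,u)=B_k(u)+\max_{0\le t_1\le\dots\le t_{k-1}\le u}\sum_{r<k}(B_r-B_{r+1})(t_r).$$
The replacement error is a sum over turning points, and bounding it term by term gives $3/7$.

To obtain cancellation, we reduce a long stretch of the environment to a problem of this form with only a few turning points. The central one maximizes a single difference of Brownian motions, so the law around it can be computed (Section 3). This gives square-root concentration for local observables along a Brownian geodesic (Section 4). A law of large numbers for such observables in the exponential model is due to [MSZ]. An induction on scales then handles the fact that the perturbation moves the optimal path (Section 5).

We also use Brownian resampling in the spirit of [CH], comparison with stationary profiles as in [BBS], and the Bessel picture near a geodesic from [DSV].

## 2. Brownian tools

### Shape and localization

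By [Ba, GTW], $L_{0,\ell}(0,u)$ has the law of $\sqrt u\,\lambda_\ell$. By [TW], $\ell^{1/6}(\lambda_\ell-2\sqrt\ell)\Rightarrow F_2$. By [LR], together with Gaussian concentration for very large $t$,
$$P(|\lambda_\ell-2\sqrt\ell|>t\ell^{-1/6})\le Ce^{-ct^{3/2}}.$$
Put $K=\log^2k$. A union bound on a fine grid and Brownian continuity give, w.o.p. and simultaneously for all endpoints,
$$|L_{i,i+\ell}(x,x+u)-\ell-u+\psi_\ell(u)|\le K\big(\ell^{1/3}+\ell^{-1/6}|u-\ell|^{1/2}\big).\tag{2.1}$$
Likewise, w.o.p. a standard Brownian motion oscillates by at most $K\sqrt w$ on all intervals of length $w\ge1/k$. Both bounds hold on the whole real line if $k$ is replaced, inside the logarithm, by $k$ plus the sizes of the endpoints. This localizes all suprema over half-lines below. We also note that
$$\ell^{-1/3}|u-\ell|\le2(\ell^{1/3}+\psi_\ell(u)).\tag{2.2}$$

Fix $k^c\le m\le k$ and $\sigma\in[m^{2/3}/2,2m^{2/3}]$. In *scaled coordinates*, the point $x$ at time $t\in\mathbb Z/m$ is position $mt+\sigma x$ on level $mt$. Passage times become $\mathcal L=\sigma^{-1/2}(L-\ell-u)$. A Brownian profile with drift $1+\mu\sigma^{-1/2}$ becomes one with drift $\mu$. Estimate (2.1) becomes
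$$|\mathcal L_{s,s+t}(x,x+d)+t\varphi(d/t)|\le CK\big(t^{1/3}+(mt)^{-1/6}|d|^{1/2}\big).\tag{2.3}$$
Here $\varphi$ is convex, $\varphi(0)=\varphi'(0)=0$, and $\varphi''\asymp1$ on $|v|\le m^{1/3}/4$. For slopes $d/t$ in this range the error is $O(Kt^{1/3})$.

The *deficit* of a path is the Brownian passage time between its endpoints minus its Brownian weight. A *skeleton* is a sequence of points at increasing times, which we join by Brownian geodesics. *Reflection* means rotation of the model by $180^\circ$.

**Lemma 3.** *The following hold w.o.p.*

*(a) A path of duration $t\ge1$, slope $\tilde O(1)$ and deficit at most $\rho t^{1/3}$, where $K\le\rho\lesssim1$, stays within $C\sqrt\rho\,t^{2/3}$ of its chord.*

*(b) A path $\gamma$ between integer times, with slope $v\lesssim1$ and deficit $\tilde O(1)$, satisfies $\gamma_j-\gamma_i-v(j-i)\lesssim(j-i)^{2/3}$ for all integers $i<j$.*

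*(c) Put $\bar t=\max(t,1)$, and let $h$ be Brownian with drift $\tilde O(\bar t^{-1/3})$. If $h(x)+\mathcal L_{0,t}(x,y)$ is within $\bar t^{1/3}$ of its supremum over $x$, then the geodesics from $x$ to $y$ stay within $\tilde O(\bar t^{2/3})$ of $y$.*

*Proof.* Split the path at a point at distance $e$ from its chord. The loss in the main terms of (2.3) is at least $c\min(e^2/t,m^{1/3}e)$. This exceeds the errors and the deficit unless (a) holds. The same comparison, against the choice $x=y$, gives (c).

For (b), bisect repeatedly at integer times. Subpaths have no larger deficit. By (a), the slope of a piece of length $r$ differs from its parent's by $\tilde O(r^{-1/3})$, and hence from $v$ by $\tilde O(r^{-1/3})$. Every integer interval is a union of $O(\log k)$ pieces. ∎

### Stationary profiles

Write
$$(F\oplus B)(y)=\sup_{x\le y}\{F(x)+B[x,y]\},\qquad (F\mathcal L)(y)=\sup_x\{F(x)+\mathcal L(x,y)\},$$
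with operations read from left to right. In unscaled coordinates, let $h_0$ be an independent Brownian motion with positive drift. Define the *stationary profiles* $h_i=h_{i-1}\oplus B_i$ and the *dual lines* $B_i^*=h_{i-1}+B_i-h_i$. A star denotes passage times in the dual lines.

**Lemma 4.** *The increment processes of $B_1^*,\dots,B_j^*,h_j$ are independent, with the laws of those of $B_1,\dots,B_j,h_0$. Moreover, in scaled coordinates, for $s<t$ and any $F$,*
$$h_s(x)=\inf_y\{h_t(y)-\mathcal L^*_{s,t}(x,y)\},\tag{2.4}$$
$$(F\oplus h_s)\mathcal L_{s,t}=(F\mathcal L^*_{s,t})\oplus h_t .\tag{2.5}$$

*Proof.* The first statement is the Brownian Burke theorem [OY1], iterated. Identity (2.5) is a form of the Pitman isometry [BBO, DOV]. It suffices to check both identities for one unscaled line.

Put $X=B_1-h_0$ and $I(y)=\inf_{x\le y}X(x)$, so that $h_1=B_1-I$ and $B_1^*=h_0+I$. Then (2.4) says $\sup_{y\ge x}(2I-X)(y)=I(x)$. This holds because $X$ eventually hits $I(x)$. Identity (2.5) says
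$$\max_{[x,y]}(2I-X)=I(x)+I(y)-\min_{[x,y]}X,$$
which is immediate in each of the cases $I(y)=I(x)$ and $I(y)<I(x)$. ∎

In particular, the last profile and the dual lines determine the original lines.

**Lemma 5.** *Let $t\ge1$, $K\le\rho\lesssim1$ and $\mu=\rho^2t^{-1/3}$. Let $h^-$ be the stationary profile at time $t$ with drift $-\mu$, started at time $0$. Using extra randomness, one can construct a Brownian motion $e$ with drift $\mu$, whose increments are independent of those of $h^-$, with the following properties. The process $h^+=e\oplus h^-$ is Brownian with drift $\mu$, and w.o.p.*
$$h^-[y,y']\le\mathcal L_{0,t}(x,y')-\mathcal L_{0,t}(x,y)\le h^+[y,y']$$
*whenever $y<y'$ are within $\rho t^{2/3}$ of $x$. For fixed $y$, the increments of $h^+$ to the left of $y$ are independent of those of $h^-$ to the right of $y$.*

*Proof.* Take an independent Brownian motion $e_0$ with drift $\mu$, and start a second stationary profile from $e_0\oplus h_0^-$. By Lemma 4, at time $t$ it equals $e\oplus h^-$ with $e=e_0\mathcal L^*_{0,t}$. The distributional claims follow.

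By (2.3), $h_0^-(x')-h_0^-(y')+\mathcal L_{0,t}(x',y')$ is at least $c'\rho^4t^{1/3}$ at $x'=y'-c\mu t$, for small $c$. It is at most $C\rho^3t^{1/3}$ for $x'\ge x$. So its maximizer $x'$ lies to the left of $x$, and path crossing gives
$$h^-[y,y']\le\mathcal L_{0,t}(x',y')-\mathcal L_{0,t}(x',y)\le\mathcal L_{0,t}(x,y')-\mathcal L_{0,t}(x,y).$$
The upper bound is proved in the same way. ∎

### Two probability estimates

**Lemma 6.** *Let $X_1,X_2,X_3$ be independent Brownian motions with drifts $\tilde O(R^{-1/2})$. Up to negligible errors,*
$$P\big(X_2[0,y]\le X_3[0,y]+\delta\ \text{ for } 0\le y\le R\big)\lesssim\delta/\sqrt R,$$
$$P\big(X_1[0,a]+X_2[a,y]\le X_3[0,y]+\delta\ \text{ for }0\le a\le y\le R\big)\lesssim\delta^2/R .$$

*Proof.* After dividing $R$ by a power of $\log k$, the Girsanov density removing the drifts is bounded w.o.p. So assume that the drifts vanish. The first bound is then the reflection principle.

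Pitman's theorem [P] says that twice the running maximum of a Brownian motion, minus the motion, is a three-dimensional Bessel process. As in the two-letter case of [HL], it gives the identity of processes
$$\max_{0\le a\le y}(X_1[0,a]+X_2[a,y])\overset d=\tfrac12(X_1+X_2)[0,y]+|Z(y)|/\sqrt2,$$
where $Z$ is an independent three-dimensional Brownian motion.

The second event therefore says that a four-dimensional Brownian motion, started on the axis at height $\sqrt{2/3}\,\delta$, stays in the cone $\{|z|\le\sqrt3\,b\}$. The harmonic polynomial $3b^2-|z|^2$ is positive inside this cone and vanishes on its boundary. When this homogeneous harmonic function has degree $d$, the survival probability from a fixed point is $O(R^{-d/2})$ [DB]. Here $d=2$, and scaling gives the claim. ∎

**Lemma 7.** *Fix endpoints with integer duration $t$ and slope $\tilde O(1)$, an intermediate integer time, and $\delta\lesssim t^{1/3}$. There is $K'\lesssim1$ such that the following holds for $1/k\le r\le t^{2/3}$ and $N\ge2$. The probability that $N$ points at that time, more than $r$ apart, all lie on paths of deficit at most $\delta$ is at most*
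$$3(K'\delta/\sqrt r)^{\lceil2N/3\rceil-1}$$
*plus a negligible term.*

*Proof.* By scaling and reflection, assume that the slope is zero and the intermediate time is at least $t/2$. Let $P$ and $Q$ be the passage profiles from the start and to the end. Lemma 3(a) confines the points to a range $\tilde O(t^{2/3})$.

Take three grids of mesh $r$, shifted by $r/3$. For one of them, at least $N'=\lceil2N/3\rceil$ of the points lie in the central two thirds of distinct grid intervals.

The profile $P$ is the top curve of a system of nonintersecting Brownian motions [OY2]. Given its grid values and the other curves, it consists of independent Brownian bridges conditioned to stay above the second curve [CH]. Write the bridge on the $l$th interval as $\xi_l$ times the unit tent function, plus two half-bridges. Condition also on these half-bridges and on $Q$. The $\xi_l$ are now independent $N(0,r/4)$ variables, each conditioned to exceed a threshold.

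By Lemma 5, w.o.p. all $\xi_l\le K''\sqrt r$, with $K''\lesssim1$. In this range their hazard rates are at most $CK''/\sqrt r$. The maximum $Z_l$ of $P+Q$ over the central part of interval $l$ increases in $\xi_l$ at rate at least $1/3$. So it obeys the same hazard bound, with a larger $C$.

Condition on the $N'$th largest $Z_l$ and on the set of indices above it. Each of those $N'-1$ variables lies within $\delta$ of it, with $\xi_l\le K''\sqrt r$, with probability at most $CK''\delta/\sqrt r$, independently. ∎

## 3. The local law around a geodesic

Work in scaled coordinates, and fix a perfect cube $M\in[k^c,k]$. *Block $j$* is the time interval $[j-1,j]$. An *observable* is a jointly measurable random function $f(x,y)$ attached to block 1, with $|f|\le1$, whose conditional mean given the lines

* depends only on $x,y$ and the increments in that block within distance $\tilde O(1)$ of $x$;
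* is covariant under spatial shifts in $M^{-1/3}\mathbb Z$.

Let $1\le s\le M$ be an integer, $R=s^{2/3}$, and $K\le\rho\lesssim1$. The *sheet* of the slab $[-2s,2s+1]$ is the function
$$\mathcal S(x,z)=\mathcal L_{-2s,2s+1}(x,z)\quad\text{on the band }|z-x|\le\rho R,\ |x|\le k .$$
Let $\gamma$ be the geodesic from $x$ to $z$. Break ties by minimizing $\gamma_1$ and then $\gamma_0$.

**Proposition 8.** *There are linear functionals $\nu,\kappa$, independent of $s$, with $\nu(1)=1$, $\kappa(1)=0$, $|\nu(f)|\le1$ and $\kappa(f)\lesssim1$, such that the following holds. For each interval $I$ of length $R$, the variable*
$$U(I)=\sup_{x\in I,\ |z-x|\le\rho R}\big|E[f(\gamma_0,\gamma_1)\mid\mathcal S]-\nu(f)\big|$$
*satisfies $E\,U(I)\lesssim s^{-2/3}+|\kappa(f)|s^{-1/3}$.*

*Proof.* Replace $f$ by its conditional mean given the lines. By measurable selection, it suffices to bound
$$E\big[\Phi\cdot(f(\gamma_0,\gamma_1)-\nu(f))\big],\tag{3.1}$$
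where $x\in I$, $z$ and $\Phi\in[-1,1]$ are functions of $\mathcal S$. We may assume that $R$ exceeds any given power of $\log k$, since otherwise the claim is trivial. The pathwise statements below hold w.o.p.

**Step 1: reduction to four turning points.** Start a stationary profile at time $-2s$ with drift $-\mu$, where $\mu=\rho^4R^{-1/2}$. Run it to time $1$, and write $H=h_0$ and $H_1=h_1$.

Let $F_x$ equal $\mathcal L_{-2s,-s}(x,\cdot)$ on the window $|\cdot-x|\le\rho^2R$, and $-\infty$ elsewhere. Put $b_x=F_x\mathcal L^*_{-s,0}$. We claim that
$$P_x(y):=\mathcal L_{-2s,0}(x,y)=(b_x\oplus H)(y)\qquad(|y-x|\le5\rho R).\tag{3.2}$$
By (2.5), the right side is $(F_x\oplus h_{-s})\mathcal L_{-s,0}$. By Lemma 5, $F_x\oplus h_{-s}=F_x$ on the window. To the right of the window it is at most $CK\sqrt R$, so those points contribute at most $-c\rho^4\sqrt R$ by (2.3). On the other hand $P_x(y)\ge-C\rho^2\sqrt R$, and its geodesic crosses the window by Lemma 3(a). This proves (3.2).

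The reflected construction on $[1,2s+1]$ gives a Brownian motion $G$ with drift $-\mu$ and functions $c_z$ such that
$$Q_z(y):=\mathcal L_{1,2s+1}(y,z)=\sup_{a'\ge y}\{G[y,a']+c_z(a')\}\qquad(|y-z|\le5\rho R).$$

By Lemma 3, choose $K_1\lesssim1$ that bounds $|\gamma_1-\gamma_0|$ for all band geodesics, and also bounds $|y_0-y|$ for all maximizers in
$$H_1(y)=\max_{y_0}\{H(y_0)+\mathcal L_{0,1}(y_0,y)\}.\tag{3.3}$$
Then
$$\mathcal S(x,z)=\max\big\{b_x(a)+H[a,y_0]+\mathcal L_{0,1}(y_0,y_1)+G[y_1,a']+c_z(a')\big\},\tag{3.4}$$
over quadruples with $a\le y_0$, $y_1\le a'$, $|y_0-y_1|\le K_1$ and $|y_1-x|\le4\rho R$.

If a quadruple has deficit at most $\sqrt R$, then $y_0,y_1$ are within $2\rho R$ of $x$, by Lemma 3(a). Also $y_0-a\le R$, because $b_x\le CK\sqrt R$, while $H[a,y_0]\le-\rho^4\sqrt R/2$ if $y_0-a\ge R$. Similarly $a'-y_1\le R$.

**Step 2: local coordinates.** Let $\Omega$ be the configuration of increments of $H_1$, $G$ and all the dual lines. These processes are independent and determine the slab.

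By (2.4), each profile in block 1 is an infimum over dual paths ending on $H_1$. By Lemma 3(c), reflected, these paths may be restricted to tubes of width $\tilde O(1)$. The original lines are recovered from $B_i=B_i^*+h_i-h_{i-1}$. Together with Lemma 3(a), this gives an integer $\Lambda$, with $2K_1+2\le\Lambda\lesssim1$, that has the following property.

> **(Loc)** Let $y$ be an integer, $y_1\in[y,y+1]$ and $|y_0-y_1|\le K_1$. Then $H(y_0)-H_1(y)$, $\mathcal L_{0,1}(y_0,y_1)$ and $f(y_0,y_1)$ are w.o.p. given by a fixed rule applied to the increments on $[y-\Lambda,y+\Lambda]$ of $H_1$ and of the dual lines of block 1.

The rule is to restrict every optimization to its tube. It is shift covariant. Neither the rule nor $\Lambda$ depends on $s$.

**Step 3: resampling that preserves the sheet.** Put $X=H_1-G$. Let $J=[j_-,j_+]$ have integer endpoints and length $w\le R$, and let $J^+$ be its $3\Lambda$-neighbourhood. Let $\mathcal O_J$ record

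* all dual increments, except those of block 1 on $J$;
* the increments of $H_1$ and $G$ outside $J$, and their total increments across $J$;
* the number $\max_JX-X(j_-)$.

Let $\Omega^J$ be a conditionally independent copy of $\Omega$ given $\mathcal O_J$. All our w.o.p. statements apply to both configurations. We normalize $H_1$ and $G$ to agree off $J$ in the two. By (Loc), the two versions of $H$ then agree off $J^+$. The versions of $H$, and those of $G$, differ by $\tilde O(\sqrt w)$ everywhere.

Call $J$ *$\delta$-clear* if both of the following hold.

1. For no band endpoints does a quadruple of deficit at most $\delta$ have $a\in J^+$ or $a'\in J^+$.
2. For no $x'$ does a point $a\in J^+$ come within $\delta$ of the infimum $h_{-s}(x')=\inf_a\{H(a)-\mathcal L^*_{-s,0}(x',a)\}$. The reflected statement holds for $G$.

Put $\delta_w=K_2\sqrt w$, where $K_2$ is a sufficiently large power of $\log k$.

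*Claim.* If $J$ is $\delta_w$-clear in either configuration, then the sheets coincide. Moreover, for each pair of band endpoints, $\gamma_1\in J$ in one configuration exactly when this holds in the other, and in that case $\gamma_1=\arg\max_JX$. Finally, if $J$ is $2\delta_w$-clear in $\Omega$, then it is $\delta_w$-clear in $\Omega^J$.

Indeed, condition 2 shows that $h_{-s}$ is unchanged. So the lines below time $-s$ are unchanged, and hence so is $b_x$. The same holds for $c_z$. Every quadruple's value therefore changes by $\tilde O(\sqrt w)$, as does each expression in condition 2. This proves the last assertion. It also shows that optimal quadruples in both configurations have $a,a'\notin J^+$.

Consider such a quadruple. If $y_1$ is farther than $\Lambda+1$ from $J$, its value is unchanged by (Loc). Otherwise $a$ lies to the left of $J^+$ and $a'$ to the right. The optimization over $y_0$ is then (3.3), and the value is
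$$(b_x-H)(a)+X(y_1)+(G+c_z)(a').$$
The same value is available in the other configuration: keep $y_1$ if $y_1\notin J$, and otherwise use the new maximizer of $X$ on $J$. The claim follows by symmetry between the configurations.

**Step 4: clearness rarely fails.** Let $\mathcal B_w$ be the event that the selected $\gamma_1$ lies in some $J$ of length $w$ that is not $2\delta_w$-clear. We show that
$$P(\mathcal B_w)\lesssim w/R.\tag{3.5}$$
In this step $\delta$ denotes deterministic quantities of size $\tilde O(\sqrt w)$. We may assume that all of them are at most $\sqrt R$, since otherwise (3.5) is trivial.

Apply Lemma 5 to the dual lines on $[-s,0]$, with a sufficiently large width parameter. It gives Brownian motions $b^\pm$ that bound the increments of $b_{x'}$ and of $\mathcal L^*_{-s,0}(x',\cdot)$ in all the ranges used below. These ranges are $\tilde O(R)$ by Step 1 and Lemma 3(c). The reflected lemma gives $G^+$ with
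$$G[y,y']\le-Q_{z'}[y,y']\le G^+[y,y'].$$
All drifts are $\tilde O(R^{-1/2})$. In particular, moving an argument of any of our profiles by $\tilde O(w)$ costs at most $\delta$.

On $\mathcal B_w$, choose $y\in w\mathbb Z$ within $w$ of $\gamma_1$. There are $\tilde O(R/w)$ possible values. Since $\mathcal L_{0,1}\lesssim1$ on steps of size at most $K_1$, optimality of $\gamma$ gives
$$P_x(y')+Q_z(y')\le P_x(y)+Q_z(y)+\delta\qquad(|y'-y|\le R).\tag{3.6}$$
The rest of this step uses only the two outer parts of the slab. By reflection, we may assume that clearness fails on the lower side. We claim that
$$H[a,y]\le b^+[a,y]+\delta\qquad(y-R\le a\le y),\tag{3.7}$$
$$b^-[y,a]+H[a,y']\le\max_{y\le y''\le y'}\{H[y,y'']+G^+[y'',y']\}+\delta\qquad(y\le a\le y'\le y+R).\tag{3.8}$$

If condition 2 fails, then $y$ minimizes $H-\mathcal L^*_{-s,0}(x',\cdot)$ up to $\delta$. This gives (3.7). It also gives $b^-[y,a]\le H[y,a]+\delta$, which implies (3.8) with $y''=y'$.

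Suppose instead that condition 1 fails, for endpoints $(x',z')$ and a quadruple with second coordinate $y_0$. Put $y_*=\max(y,y_0)$. For all $a\le y'$ in range,
$$b_{x'}(a)+H[a,y']+Q_{z'}(y')\le b_{x'}(y)+H[y,y_*]+Q_{z'}(y_*)+\delta .$$
Taking $y'=y_*$ gives (3.7). If $y_*<y'$, the display gives (3.8) with $y''=y_*$. If $y_*\ge y'$, apply it to the pair $(a,y_*)$ to get $b^-[y,a]\le H[y,a]+\delta$, as before.

By (3.6), $H[y,y'']\le P_x[y,y'']\le G^+[y,y'']+\delta$. So (3.8) yields
$$b^-[y,a]+H[a,y']\le G^+[y,y']+\delta\qquad(y\le a\le y'\le y+R).\tag{3.9}$$

On the left, (3.6) gives $G[y',y]\le P_x[y',y]+\delta$. Let $a_0$ be a maximizer in $P_x(y)=(b_x\oplus H)(y)$, and let $y-R\le a\le y'\le y$. Then
$$H[a,y']+P_x[y',y]\le\begin{cases}H[a,y],&a_0\le y',\\ b_x[a,a_0]+H[a_0,y],&a_0>y'.\end{cases}$$
In both cases (3.7) yields
$$H[a,y']+G[y',y]\le b^+[a,y]+\delta\qquad(y-R\le a\le y'\le y).\tag{3.10}$$

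For fixed $y$, the six one-sided Brownian motions in (3.9) and (3.10) are independent, by Lemmas 4 and 5. Lemma 6 bounds the probability that both hold by $\tilde O((w/R)^2)$. Summing over $y$ proves (3.5).

**Step 5: the law near a maximum.** Fix an integer $y\in J$, and let $\Delta=1+\operatorname{dist}(y,\partial J)$. The *local data* are the increments on $[y-\Lambda,y+\Lambda]$ of $H_1$, $G$ and the dual lines of block 1.

Let $\hat f_y=f(y_0,y_1)$, where $y_1=\arg\max_{[y,y+1]}X$ and $y_0$ is the leftmost maximizer in (3.3) at $y_1$. We compute it by the rule in (Loc), so it is a function of the local data.

The processes $X$ and $V=H_1+G$ are independent Brownian motions of variance $2$. Their drifts do not affect conditional laws given $\mathcal O_J$, so set them to zero. Let $A$ be the event that the maximum of $X$ on $[y-\Lambda,y+\Lambda]$ is attained in $[y,y+1]$. Let $d_\pm$ be that maximum minus $X(y\pm\Lambda)$, and put $V_y=V[y-\Lambda,y+\Lambda]$. Define
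$$\nu(f)=\frac{E[\hat f_y\,1_Ad_-d_+]}{E[1_Ad_-d_+]},\qquad\kappa(f)=\frac{E[\hat f_yV_y\,1_Ad_-d_+]}{E[1_Ad_-d_+]}.$$
These do not depend on $y$ or $s$. They have the stated properties because $V_y$ is centered and independent of $X$. The denominator is bounded below, by the arcsine law and the decomposition into two meanders at the maximum.

Suppose that $\Delta$ exceeds a large power of $\log k$. Put $Z_\pm=\max_JX-X(j_\pm)$, $V_J=V[j_-,j_+]$, $\tau_\pm=|j_\pm-y|-\Lambda$ and $\tau=\tau_-+\tau_+$. Let $g_\tau$ be the $N(0,2\tau)$ density. Given the local data, the density of $(Z_-,Z_+,V_J)$ on the event $\{\arg\max_JX\in[y,y+1]\}$ is
$$1_A\,g_\tau(V_J-V_y)\prod_\pm\big(g_{\tau_\pm}(Z_\pm-d_\pm)-g_{\tau_\pm}(Z_\pm+d_\pm)\big),$$
by the reflection principle. Note that
$$g_\tau(Z-d)-g_\tau(Z+d)=2g_\tau(Z)e^{-d^2/4\tau}\sinh(dZ/2\tau).$$
W.o.p. we have $d_\pm,V_y\lesssim1$, $Z_\pm\lesssim\sqrt{\tau_\pm}$ and $V_J\lesssim\sqrt w$. As a function of the local data, the density is then proportional to
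$$1_A\,d_-d_+\Big(1+\frac{V_JV_y}{2\tau}+\tilde O(1/\Delta)\Big).$$
Bayes' formula gives, outside an event of negligible probability,
$$E\big[\hat f_y\mid\mathcal O_J,\ \arg\max\nolimits_JX\in[y,y+1]\big]-\nu(f)\lesssim\frac1\Delta+\frac{|\kappa(f)|}{\sqrt w}.\tag{3.11}$$
For smaller $\Delta$ this bound is trivial.

**Step 6: choosing the interval.** Take nested dyadic partitions with lengths $1,2,\dots,w_0$, where $R/2<w_0\le R$. Shift them all by an independent uniform integer in $[0,w_0)$. Generate each $\Omega^J$ from $\mathcal O_J$ and an independent auxiliary variable. Add the shift and all auxiliary variables to every $\mathcal O_J$.

Call $J$ *good* if it is $\delta_w$-clear in $\Omega^J$. Since $\mathcal O_{J'}\subset\mathcal O_J$ for $J'\supset J$, the event that $J$ is a maximal good interval belongs to $\mathcal O_J$. On this event, Step 3 lets us compute $\Phi$, $x$, $z$ and $1\{\gamma_1\in J\}$ from $\Omega^J$, which is $\mathcal O_J$-measurable. If also $\gamma_1\in J$, then $f(\gamma_0,\gamma_1)=\hat f_y$ with $y=\lfloor\arg\max_JX\rfloor$.

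We may therefore split (3.1) according to $y$ and the maximal good interval containing $\gamma_1$, and apply (3.11). If there is no such interval, then $\mathcal B_1$ occurs. If its length is $w<w_0$, then $\mathcal B_{2w}$ occurs.

These events, and $\gamma_1$, are independent of the shift. Averaging $1/\Delta$ over the shift gives $\tilde O(1/w)$. By (3.5), the quantity (3.1) is
$$\lesssim\frac1R+\sum_{w\le w_0\text{ dyadic}}\frac wR\Big(\frac1w+\frac{|\kappa(f)|}{\sqrt w}\Big)\lesssim\frac1R+\frac{|\kappa(f)|}{\sqrt R}.\qquad∎$$

## 4. Square-root concentration along a geodesic

Let $f_j$ be copies of an observable $f$ such that the pairs (block $j$, $f_j$) are i.i.d.

**Proposition 9.** *There are $\alpha_f,\beta_f\lesssim1$ with the following property. Fix $\eta>0$, an integer $1\le N\le M$, and deterministic $x,z$ with $z-x\lesssim N$. W.o.p. the geodesic $\gamma$ from $(x,0)$ to $(z,N)$ satisfies*
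$$\Big|\sum_{j=1}^Nf_j(\gamma_{j-1},\gamma_j)-\alpha_fN-\beta_f(z-x)\Big|\le k^\eta\Big(M^{1/2}+M^{1/6}\frac{(z-x)^2}N\Big).$$

*Proof.* The geodesic is almost surely unique. Take $x\in[0,1]$, and first assume $|z-x|\le2N^{2/3}$. Abbreviate $f_j=f_j(\gamma_{j-1},\gamma_j)$.

**A product bound.** Fix $r$ and indices $j_1,\dots,j_r$. Let $d_i$ be the distance from $j_i$ to the other indices and to $\{0,N+1\}$, or $1$ if that distance is zero. We claim that
$$E\prod_{i=1}^r(f_{j_i}-\nu(f))\lesssim\prod_{i=1}^r\big(d_i^{-2/3}+|\kappa(f)|d_i^{-1/3}\big).\tag{4.1}$$
Put $s_i=\lfloor(d_i-1)/4\rfloor$. Whenever $s_i\ge1$, surround block $j_i$ by the slab of Section 3 with $s=s_i$. These slabs are disjoint and contain none of the other blocks $j_l$. Number them so that $s_1\ge s_2\ge\cdots$.

By Lemma 3(b), for a suitable $\rho\lesssim1$ the geodesic w.o.p. crosses each slab inside its band. Its crossing points are then determined by the sheets and the environment outside the slabs. Given these data, the slabs are independent. Up to a negligible error, the absolute value of the left side of (4.1) is therefore at most
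$$2^rE\prod_iU_i(I_i).$$
Here the product runs over the slabs, and $I_i$ is the interval of the grid $s_i^{2/3}\mathbb Z$ through which $\gamma$ enters slab $i$.

The intervals $I_i$ are random, and we decouple them as follows. Form a new environment by replacing slabs $i,i+1,\dots$ with independent copies. All band values of these slabs are $\tilde O(s_i^{1/3})$ in both environments, and both geodesics cross inside the bands. So the old entrance point to slab $i$ lies on a path of deficit $\delta\lesssim s_i^{1/3}$ in the new environment.

Let $\mathcal C_i$ be the set of grid intervals containing a point with this last property. W.o.p. $|\mathcal C_i|\lesssim1$. This follows from Lemma 7 with spacing $(2K'\delta)^2$ and $\lceil\log^2k\rceil$ points, or from Lemma 3(a) if that spacing exceeds $N^{2/3}$. Redefine $\mathcal C_i$ to be empty when this bound fails.

It remains to bound $E\prod_i\sum_{I\in\mathcal C_i}U_i(I)$. The original slab $i$ is independent of $\mathcal C_1,\dots,\mathcal C_i$ and $U_1,\dots,U_{i-1}$ jointly. Integrate out the slabs from last to first and use Proposition 8. This proves (4.1).

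**Removing $\kappa$.** Let $K_0\lesssim1$ bound the steps of $\gamma$ w.o.p. Let $f^0(x,y)$ be $(y-x)/K_0$, clipped to $[-1,1]$. Then $\sum_jf_j^0=(z-x)/K_0$ w.o.p. Apply (4.1) with $r=1$ and $N=M$, sum over $j$, and compare the cases $z-x=0$ and $z-x=M^{2/3}$. This gives
$$M^{2/3}\lesssim M^{1/3}+|\kappa(f^0)|M^{2/3}.$$
Since $M\ge k^c$, we get $1/\kappa(f^0)\lesssim1$. So we can subtract from $f$ a combination of $1$ and $f^0$, with coefficients $\tilde O(1)$, to obtain $\tilde f$ with $\nu(\tilde f)=\kappa(\tilde f)=0$. W.o.p. the subtracted terms sum along $\gamma$ to an expression $\alpha_fN+\beta_f(z-x)$.

**Moments.** By (4.1),
$$E\Big(\sum_j\tilde f_j\Big)^{2r}\lesssim\sum_{j_1\le\dots\le j_{2r}}\prod_id_i^{-1/2}.$$
Let $g_0,\dots,g_{2r}$ be the successive gaps in $0,j_1,\dots,j_{2r},N+1$. Use $d_i^{-1/2}\le(g_{i-1}\vee1)^{-1/2}+(g_i\vee1)^{-1/2}$ and expand the product.

In each term, gap $i$ has exponent $-e_i/2$, where $e_i\in\{0,1,2\}$ and $\sum e_i=2r$. Some $e_i$ is zero, and that gap is determined by the others. Summing freely over the other $2r$ gaps gives $\tilde O(\prod M^{1-e_i/2})=\tilde O(M^r)$. Since $r$ is arbitrary, Markov's inequality gives $|\sum_j\tilde f_j|\le k^\eta M^{1/2}$ w.o.p.

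**Other slopes.** Put $h=M^{-1/3}$, and let $v\in h\mathbb Z$ with $v\lesssim1$. Brownian scaling by the factor $1+\sigma v/m$ replaces the coordinate $x$ by $x-vt$, and $\sigma$ by $\sigma/(1+\sigma v/m)$. By covariance, the $f_j$ remain i.i.d. observables. So there is an affine function $A_v$ such that, w.o.p.,
$$\Big|\sum_jf_j-NA_v(v')\Big|\le k^\eta M^{1/2}\quad\text{if }v'=(z-x)/N\in[v-h,v+h].$$
Taking $N=M$ shows that $|A_v-A_{v+h}|\le2k^\eta M^{-1/2}$ on $[v,v+h]$. Their slopes thus differ by at most $4k^\eta M^{-1/2}/h$. Summing these differences gives
$$|A_v(v')-A_0(v')|\le Ck^\eta M^{-1/2}(1+v'^2/h^2).$$
Multiply by $N$ and decrease $\eta$ to finish. ∎

## 5. Proof of Theorem 2

Take $\eta$ small in terms of $c$, and let $M=\lfloor k^{\eta/3}\rfloor^3$. The *scales* are the powers $m=M^r\le k$; their number is bounded. Put
$$\theta_m=\varepsilon Mm^{1/6+\eta},\qquad\text{so that }\theta_m\le M^{-40}.$$
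Write $D=T-L$. Call a scale $m$ *controlled* if w.o.p., for all passage problems across $m$ lines with horizontal length $u\le k^2$,
$$D\lesssim\theta_m(m^{1/3}+\psi_m(u)).$$
Scales $m\le M^2$ are controlled, because $|D|\le\varepsilon(m+u)\le\varepsilon(3m+2\psi_m(u))$.

We may subtract $\alpha+\beta(y-x-1)$ from every $W_i(x,y)$. This subtracts $\alpha\ell+\beta(u-\ell)$ from $D$ and does not change optimal paths. By (2.2), it preserves control of all scales up to $m$, provided that
$$\alpha\lesssim\theta_mm^{-2/3},\qquad\beta\lesssim\theta_mm^{-1/3}.\tag{5.1}$$

**Lemma 10.** *Suppose that all scales up to $m$ are controlled. Split $\ell$ consecutive lines into $O(M)$ groups whose sizes are scales at most $m$. W.o.p.,*
$$D\lesssim\theta_m(Mm^{1/3}+\psi_\ell(u)).$$
*The same bound holds for the deficit of the skeleton, at the group boundaries, of any $T$-optimal path.*

*Proof.* For a skeleton, let $\Psi$ be the sum of $\psi$ over its steps. By (2.1) and (2.2), its $L$-weight differs from $\ell+u-\Psi$ by at most $\Psi/4+\tilde O(Mm^{1/3})$. Its $T$-weight differs from its $L$-weight by $\tilde O(\theta_m(Mm^{1/3}+\Psi))$. The straight skeleton has $\Psi=\psi_\ell(u)$. Hence the optimal skeletons of both models have $\Psi\lesssim Mm^{1/3}+\psi_\ell(u)$, and both claims follow. ∎

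**Lemma 11.** *If $m\ge M^2$, $Mm\le k$, and all scales up to $m$ are controlled, then $Mm$ is controlled after a subtraction satisfying (5.1).*

*Proof.* Use scaled coordinates with $\sigma=m^{2/3}$, and write $\theta=\theta_m$. Let $\mathcal D_j$ be $m^{-1/3}D$ across block $j$. By shift invariance it suffices to treat endpoints $(x,0),(z,M)$ with $x\in[0,1]$. First suppose that $v=(z-x)/M$ lies in $[-1,1]$.

Let $\pi^L$ and $\pi^T$ be optimal skeletons of the two models at integer times. Then
$$\sum_j\mathcal D_j(\pi^L_{j-1},\pi^L_j)\le m^{-1/3}D\le\sum_j\mathcal D_j(\pi^T_{j-1},\pi^T_j).\tag{5.2}$$
Let $\pi$ be either skeleton. By Lemma 10 its deficit is $\tilde O(\theta M)$. By Lemma 3(b), its steps have size at most $K_3-2$, for some $K_3\lesssim1$. We will cut $\pi$ into a few pieces, each close to a Brownian geodesic between grid points.

**The observable.** A $T$-optimal path across one block, with displacement at most $K_3$, stays in a tube of width $\tilde O(1)$. To see this at a given level, apply Lemma 10 with a group boundary at that level, and then Lemma 3(a).

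For $|y-x|\le K_3$, define $f_j(x,y)$ to be $\mathcal D_j(x,y)/(K_4\theta)$, with both optimizations restricted to the tube and the result clipped to $[-1,1]$. Set $f_j=0$ otherwise. This is an observable, since $\sigma M^{-1/3}$ is an integer. For a suitable $K_4\lesssim1$, w.o.p. $\mathcal D_j=K_4\theta f_j$ on all steps of size at most $K_3$.

**Regular times.** Put $\tau=1/M$, $R=\tau^{2/3}$ and $\zeta=M^{-10}$. The *grid* is $\zeta\mathbb Z\cap[-M^2,M^2]$.

A Brownian geodesic of integer duration and slope $\tilde O(1)$ moves by $\tilde O(R)$ during its first and last $\tau$ units of time. This is Lemma 3(b) at scale $m/M$. By Lemma 10 at that scale, the same holds for $T$-optimal paths across a block with displacement $\tilde O(1)$.

At each integer time $j$, apply Lemma 5 at scale $m/M$ to $[j-\tau,j]$, and its reflection to $[j,j+\tau]$. Choose the width large enough to cover the movements just described. We obtain $h^-$ and $h^+=e\oplus h^-$, and their reflected counterparts $G^-$ and $G^+$. Use independent extra randomness for different $j$.

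Call a grid point $y$ a *candidate* if, for a suitable $\delta\lesssim\sqrt\zeta$,
$$G^-[y',y]\le h^+[y',y]+\delta\quad(y-R\le y'\le y),$$
$$h^-[y,y']\le G^+[y,y']+\delta\quad(y\le y'\le y+R).$$
The deficit of $\pi$ is below $\sqrt\zeta$, so the grid point nearest $\pi_j$ is a candidate. Call $j$ *regular* if $h^+-h^-$ and $G^+-G^-$ are constant on $[y-2\zeta,y+2\zeta]$ for every candidate $y$.

The function $h^+-h^-$ is the running maximum of $e-h^-$. If it is not constant on this interval, then $h^+(y)\le e(y)+\tilde O(\sqrt\zeta)$. Since $h^+(y')\ge e(a)+h^-[a,y']$, the first candidate condition then gives
$$h^-[a,y']+G^-[y',y]\le e[a,y]+\tilde O(\sqrt\zeta)\qquad(y-R\le a\le y'\le y).$$
This event is independent of the second candidate condition. By Lemma 6, the two together have probability $\tilde O((\zeta/R)^{3/2})$. The case of $G^+-G^-$ is the reflection of this one. Thus
$$P(j\text{ is not regular})\lesssim M^2\zeta^{-1}(\zeta/R)^{3/2}=M^{-2}.$$
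These events are independent for different $j$. So w.o.p. at most $\log k$ times are not regular.

Suppose that $j$ is regular, and move a terminal point from $\pi_j$ to $y$, where $|y-\pi_j|\le\zeta$. The two bounds in Lemma 5 coincide there. Splitting optimal paths at time $j-\tau$ gives two conclusions.

* **(R1)** Every Brownian passage time of integer duration and slope at most $K_3$ in absolute value changes by $h^-(y)-h^-(\pi_j)$, whatever its starting point.
* **(R2)** The $T$-passage time across block $j$ changes by the same amount, up to an error $\tilde O(\theta_{m/M}M^{-1/3})$, because scale $m/M$ is controlled. As $\theta_{m/M}\le M^{-1/6}\theta$, the value of $f_j$ changes by $\tilde O(M^{-1/2})$.

The reflected statements hold for initial points.

**Ambiguous intervals.** Call an integer interval $[i,j]$ *ambiguous* if the following holds for some grid endpoints with slope at most $K_3$ in absolute value: at some intermediate integer time, two points more than $\zeta$ apart lie on paths of deficit at most $\theta M^2$. By Lemma 7, this has probability
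$$\lesssim(M^2/\zeta)^2\cdot M\cdot\theta M^2\zeta^{-1/2}\le M^{-8}.$$
Intervals with disjoint interiors give independent events. So w.o.p. there are at most $\log k$ ambiguous intervals with disjoint interiors.

Discard the blocks adjacent to times that are not regular. In each remaining run, start at the left end $i$ and advance $j$ until $[i,j+1]$ is ambiguous or the run ends. Keep $[i,j]$ as a piece. If the run has not ended, discard $[j,j+1]$ and restart at $j+1$. This produces $O(\log k)$ unambiguous pieces, all of whose integer times are regular, and $O(\log k)$ discarded blocks.

**Summation.** On a piece $[i,j]$, move $\pi_i$ and $\pi_j$ to the nearest grid points. By (R1) the deficit of the piece is unchanged, so it is below $\theta M^2$. Since the piece is unambiguous, the geodesic between these grid points is within $\zeta$ of $\pi$ at every integer time. By (R2), the sums of $f$ along the two differ by $\tilde O(M^{1/2})$.

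Proposition 9 holds simultaneously for all these grid geodesics, with $M^\eta$ in place of $k^\eta$. Lemma 3(b) gives
$$(\pi_j-\pi_i)^2/(j-i)\lesssim Mv^2+M^{1/3}.$$
Each discarded block contributes $\tilde O(1)$. Adding the pieces and using (5.2), we obtain
$$m^{-1/3}D=K_4\theta\big(\alpha_fM+\beta_f(z-x)\big)+\tilde O\big(\theta M^{1/6+\eta}(M^{1/3}+Mv^2)\big).$$
Make the subtraction with $\alpha=K_4\theta\alpha_fm^{-2/3}$ and $\beta=K_4\theta\beta_fm^{-1/3}$. These satisfy (5.1). Since $m^{1/3}Mv^2\asymp\psi_{Mm}(u)$, we get the required bound for $|v|\le1$.

If $|v|>1$, then $Mm^{1/3}\le C\psi_{Mm}(u)$. The required bound then follows from Lemma 10, applied after the subtraction. ∎

After boundedly many applications of Lemma 11, all scales are controlled. The total subtracted coefficients are $o(1)$ by (5.1). For any $\ell\le k$, use the base-$M$ expansion of $\ell$ in Lemma 10. This gives
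$$D\lesssim\varepsilon M^2k^{1/6+\eta}(\ell^{1/3}+\psi_\ell(u)).$$
Since $M\le k^\eta$ and $\eta$ is arbitrarily small, Theorem 2 follows. ∎

## 6. Proof of Theorem 1

Sakhanenko's theorem [Z, Theorem 6] couples $q$ of the weights with i.i.d. standard normal variables so that the maximal difference of partial sums has $p$th moment at most $Cq$.

Take $q=\lfloor n/k\rfloor$. Independently in each cell $(i,j)$, couple the weights $\omega_{l,i}$, $jq\le l<(j+1)q$, in this way with the variables $\sqrt q\,B_i[l/q,(l+1)/q]$. Call a cell *bad* if the maximal difference exceeds $r_n=(nk)^{1/p}\log n$. This has probability at most $C/(k^2\log^pn)$. So with probability tending to one, none of the $O(k^2)$ cells meeting our rectangle is bad.

In bad cells, replace the weights by the corresponding normal variables. Call the resulting array $\tilde\omega$, and set
$$W_i(x,y)=q^{-1/2}\sum_{l=\lfloor qx\rfloor}^{\lfloor qy\rfloor}\tilde\omega_{l,i}.$$
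Then $Y(n,k)=\sqrt q\,T_{0,k}(0,n/q)$ with probability tending to one. The approximation hypothesis of Theorem 2 holds with $\varepsilon=10r_n/\sqrt q$. We have $\varepsilon\le k^{-1/6-c}$ for some $c>0$ as soon as
$$\frac{1+a}p+\frac{2a}3<\frac12,\tag{6.1}$$
which is the assumption on $a$.

Since $a<3/4$, we have $\psi_k(n/q)\le k/q^2\le k^{1/3}$ for large $n$. Theorem 2 gives a deterministic $c_n'$ such that, with probability tending to one,
$$\big|Y(n,k)-c_n'-\sqrt q\,L_{0,k}(0,n/q)\big|\le20\,r_nk^{1/2+\eta}.$$
The Brownian term has the law of $\sqrt n\,\lambda_k$, which proves the coupling statement. By (6.1), the right side is $o(n^{1/2}k^{-1/6})$ for small $\eta$. The Tracy–Widom limit follows, with $c_n=c_n'+2\sqrt{nk}$. ∎

**Corollary 12.** *Under the assumptions of Theorem 1, let $Y_n(x,s;y,t)$ be the passage time from $(\lfloor q(sk+2xk^{2/3})\rfloor,\lfloor sk\rfloor)$ to $(\lfloor q(tk+2yk^{2/3})\rfloor,\lfloor tk\rfloor)$. There are deterministic $\alpha_n,\beta_n\to0$ such that*
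$$k^{-1/3}\Big(q^{-1/2}Y_n(x,s;y,t)-(2+\alpha_n)k(t-s)-2(1+\beta_n)k^{2/3}(y-x)\Big)$$
*converges in law to the directed landscape, uniformly on compact subsets of $\{s<t\}$.*

*Proof.* For Brownian passage times, with $\alpha_n=\beta_n=0$, this is [DOV, Theorem 1.5]. A compact set involves $O(k^2)$ cells, and with probability tending to one none of them is bad. Theorem 2, with $\lceil k\log k\rceil$ in place of $k$, shows that the two rescaled fields differ by $o(1)$ uniformly on that set. ∎
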